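# Well-posedness of the supercooled Stefan problem for arbitrary planar and radial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the one-phase supercooled Stefan problem has at most one physical solution for every locally finite initial measure. This holds on the half-line and, under radial symmetry, in every dimension. On the half-line with finite mass we also prove a sharp stability estimate, uniform in time and valid through all jumps of the front. It gives propagation of chaos at the optimal worst-case rate $N^{-1/3}$. Finally, we prove path-by-path uniqueness under Brownian transport noise. The main tool is an energy estimate for the antiderivative of the difference of two solutions, adapted from Hambly and Ledger.

## 1. The problem and the results

### 1.1 Setting

Let $-u\le 0$ be the temperature of a supercooled liquid, and let $\Lambda_t$ be the distance travelled by the freezing front. The problem is
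$$
u_t=Lu:=\frac{(mu_x)_x}{2m}\quad(\Lambda_t<x<R),\qquad u(t,\Lambda_t)=0,\qquad \dot\Lambda_t=\tfrac12u_x(t,\Lambda_t).
$$
We treat three geometries. In the table, $Y$ is the diffusion with generator $L$ and state space $I$. In the last two rows, $B$ is a Brownian motion in $\mathbb R^d$ with $d\ge2$, and $r_0>0$.

| Geometry | $m(x)$ | $R$ | $Y$ | $I$ |
|---|---|---|---|---|
| planar | $1$ | $\infty$ | Brownian motion | $\mathbb R$ |
| solid ball growing outwards | $(r_0+x)^{d-1}$ | $\infty$ | $\lvert B\rvert-r_0$ | $(-r_0,\infty)$ |
| liquid ball freezing inwards | $(r_0-x)^{d-1}$ | $r_0$ | $r_0-\lvert B\rvert$ | $(-\infty,r_0)$ |

Classical solutions can blow up, so we use the probabilistic formulation of Delarue, Nadtochiy and Shkolnikov [DNS], in which the front may jump.

Put $M(x)=\int_0^xm$. The initial datum is any Radon measure $\mu$ on $[0,R)$; formally $\mu=u_0m\,dx$. Let $P=\int P_y\,\mu(dy)$, where $P_y$ is the law of $Y$ started at $y$, and let $E$ denote integration against $P$. The measure $P$ may be infinite. We write $\mathbb P,\mathbb E$ for ordinary probabilities and expectations.

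Fix $T\in(0,\infty]$. A *barrier* is a nondecreasing right-continuous function $b:[0,T)\to[0,R)$, with $b_{0-}:=0$. Its *graph* is $\{(t,z):b_{t-}\le z\le b_t\}$. Set
$$
\tau^b=\inf\{t\ge0:Y_t\le b_t\},\qquad A^b(t,z)=\{\tau^b<t\}\cup\{Y_t\le z\}.
$$
A barrier $\Lambda$ is a *solution* if
$$
M(\Lambda_t)=P(\tau^\Lambda\le t)\qquad\text{for all }t<T.
$$
A solution is *physical* if
$$
\Lambda_t=\inf\{z>\Lambda_{t-}:P(A^\Lambda(t,z))<M(z)\}\qquad\text{for all }t<T. \tag{1}
$$
Since $P(\tau^\Lambda<t)=M(\Lambda_{t-})$, this is the usual jump condition of [DIRT, DNS]. Without a jump condition, uniqueness fails.

We prove uniqueness in a larger class, defined by the inequality "$\le$" in (1). Call a solution *admissible* if
$$
P(A^\Lambda(t,z))\ge M(z)\qquad\text{for all }(t,z)\text{ in the graph of }\Lambda. \tag{2}
$$
Every physical solution is admissible.

### 1.2 Previous results

The following results concern the planar problem.

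* **Existence.** Cuchiero, Rigger and Svaluto-Ferro [CRS] showed that the least solution is physical when $\mu$ is finite with a finite first moment. See [LS2, BH] for extensions.
* **Uniqueness under conditions on the data.** In [DNS] it is proved for bounded densities that change monotonicity finitely often on compact sets. Ledger and Søjmark [LS1] proved it for $\|u_0\|_\infty<1$, and Mustapha and Shkolnikov [MS] for a class of oscillating densities.
* **The strongest uniqueness results.** Munoz [Mu] showed that short-time uniqueness implies global uniqueness. Blore and Hambly [BH] proved uniqueness for bounded densities whenever the least solution is continuous on some interval $(0,\varepsilon)$. They also observed that jumps can accumulate at $t=0$, and that case remained open.
* **Stability and particles.** Baker [Ba] studied qualitative continuity under shifts of the data. For general data, [CRS] proved propagation of chaos for a perturbed particle system. Blore, Flynn and Hambly [BFH] obtained the rate $N^{-1/2}$ when $\|u_0\|_\infty<1$, a regime without jumps.
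* **Transport noise.** Ledger and Søjmark proved global uniqueness when $\|u_0\|_\infty<1$ [LS1]. In [LS2] they constructed least solutions, and showed that jumps occur with positive probability once $u_0>1$ on some interval.

In the radial case, [GNS] proves uniqueness for a different problem, with surface tension. I know of no general uniqueness theorem through jumps for the radial problem above.

### 1.3 New results

**Theorem A (uniqueness).** In each geometry, let $\mu$ be any Radon measure. If a solution exists on $[0,T)$, then there is exactly one admissible solution on $[0,T)$. It is the least solution, and it is physical. In particular, if $\mu([0,R))<\sup M$, there is a unique global physical solution.

The other results concern the planar problem with finite mass $\alpha>0$. For fronts we use the Lévy distance
$$
d(\Lambda,\tilde\Lambda)=\inf\{h>0:\ \Lambda_t\le\tilde\Lambda_{t+h}+h\text{ and }\tilde\Lambda_t\le\Lambda_{t+h}+h\text{ for all }t\ge0\}.
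$$

**Theorem B (stability).** Let $\mu,\tilde\mu$ have the same finite mass, and let $\Lambda,\tilde\Lambda$ be their physical solutions. Suppose that $\int_0^\infty|\mu[0,x]-\tilde\mu[0,x]|\,dx\le\delta$, where $\delta>0$. Then
$$
\Lambda_t\le\tilde\Lambda_{t+h}+\frac{42\,\delta}{\sqrt h}\qquad\text{for all }t\ge0\text{ and }h\ge4\delta. \tag{3}
$$
In particular, $d(\Lambda,\tilde\Lambda)\le13\,\delta^{2/3}$ if $\delta\le1$. For every $\delta$ and every $h\ge4\delta$, the bound (3) is optimal up to the constant.

Let $Y^1,\dots,Y^N$ be independent with law $P/\alpha$. Let $P_N$ be their empirical measure, normalised to have mass $\alpha$, and let $\Lambda^N$ be the least solution for $P_N$. This is the usual particle system, in which each absorbed particle advances the front by $\alpha/N$ and cascades are resolved one particle at a time [DIRT; CRS, §3].

**Theorem C (propagation of chaos).** For every $\mu$ of mass $\alpha$ and every $0<\varepsilon\le\alpha^{-2}$,
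$$
\mathbb P\big(d(\Lambda^N,\Lambda)>13(\alpha^2\varepsilon)^{2/3}+\alpha\varepsilon\big)\le4e^{-2N\varepsilon^2}.
$$
Hence $\mathbb E\,d(\Lambda^N,\Lambda)\le C_\alpha N^{-1/3}$, uniformly in $\mu$. If $\mu$ is Lebesgue measure on $[0,1]$, then $\liminf_N N^{1/3}\,\mathbb E\,d(\Lambda^N,\Lambda)>0$.

Now fix $\sigma,\rho>0$. For a continuous path $w$ with $w_0=0$, let $P^w$ be the law, of mass $\alpha$, of $Y=Y_0+\sigma B+w$. Here $Y_0\sim\mu$, and $B$ is an independent one-dimensional Brownian motion. Let $W$ be a further independent Brownian motion.

**Theorem D (transport noise).** Let $\mu$ be any finite measure on $[0,\infty)$. For almost every path $w$ of $\rho W$, there is exactly one admissible solution $\Lambda(w)$ for $P^w$. The process $\Lambda(\rho W)$ is adapted to the usual filtration of $W$. Almost surely, the fronts of the particle systems with common noise $\rho W$ converge to it at each of its continuity points $t>0$.

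Thus the conditional McKean–Vlasov equation $\Lambda_t=\alpha\,\mathbb P(\tau^\Lambda\le t\mid W)$ has a strong admissible solution, and every physical solution coincides with it.

### 1.4 Method

Hambly and Ledger [HL] prove uniqueness for an SPDE with a fixed absorbing boundary. They smooth the solutions with a kernel and estimate the *antiderivative* of their difference, which requires very little information at the boundary. They do not consider the Stefan problem. (Their closing section mentions, without analysis, a contagion model that was later identified with its finite-mass planar case.)

We carry their idea over to the free boundary with two changes. We include the latent heat in the antiderivative, so that (2) becomes a sign condition. We also replace their $L^2$ energy by a one-sided $L^1$ energy, to which every admissible jump contributes with the favourable sign. No regularity of the front is then needed. Theorem D combines the same sign condition with a Cameron–Martin shift.

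## 2. Three order lemmas

In this section $P$ is any measure on continuous real paths. By right-continuity, $Y_{\tau^b}\le b_{\tau^b}$ whenever $\tau^b<T$. Call a barrier $b$ a *supersolution* if $P(\tau^b\le t)\le M(b_t)$ for all $t$. The construction of the least solution is Tarski's argument, as used in [LS2].

**Lemma 1.** Suppose that a supersolution exists.

1. There is a least supersolution, and it is an admissible solution.
2. If the paths are replaced by pointwise larger paths, the least solution does not increase.
3. If $M(x)=x$ and $P$ has finite mass $\alpha$, the least solution on $[0,T)$ is the restriction of the least solution on $[0,\infty)$.

*Proof.* Let $\Lambda$ be the pointwise infimum of all supersolutions. It is nondecreasing and right-continuous. Lowering a barrier delays its hitting time, so $\Lambda$ is a supersolution. The barrier $c_t=M^{-1}(P(\tau^\Lambda\le t))$ satisfies $c\le\Lambda$, so it too is a supersolution. Hence $c=\Lambda$, and $\Lambda$ is a solution.

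Suppose that $P(A^\Lambda(t,z))<M(z)$ at a point of the graph. Then $z<\Lambda_t$. Let $b=z$ on $[t,t+h)$ and $b=\Lambda$ elsewhere. As $r\downarrow t$, we have $P(\tau^b\le r)\downarrow P(A^\Lambda(t,z))$. So for small $h$ the supersolution inequality holds on $[t,t+h)$. It holds at other times because $b\le\Lambda$. This contradicts minimality and proves part 1.

For part 2, a supersolution remains one when the paths are raised. For part 3, supersolutions restrict to supersolutions, and a solution on $[0,T)$ extended by the constant $\alpha$ is a supersolution on $[0,\infty)$. ∎

**Lemma 2.** Let $a,b$ be barriers with $a_t\ge b_t$ for some $t$. Let $s$ be the first such time, and put $z=b_s$. Then $(s,z)$ lies in the graph of $a$, and $A^a(s,z)\subset\{\tau^b\le s\}$.

*Proof.* The first time exists by right-continuity. We have $a<b$ on $[0,s)$, so $a_{s-}\le b_s\le a_s$. The inclusion follows. ∎

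**Lemma 3.** If $\Lambda$ is admissible and $\tau=\tau^\Lambda$, then
$$
P(\tau\le t,\ Y_\tau\le z)\ge M(z)\qquad\text{for }0\le z\le\Lambda_t .
$$

*Proof.* Let $s=\inf\{r:\Lambda_r\ge z\}\le t$. Then $(s,z)$ lies in the graph, and $A^\Lambda(s,z)\subset\{\tau\le t,\ Y_\tau\le z\}$. ∎

## 3. The antiderivative

Return to the setting of §1.1. Let $\Lambda$ be any solution, admissible or not, and let $\tau=\tau^\Lambda$. The stopped path stays in $[0,R)$. Define
$$
Q(t,x)=M(x)-P(Y_{t\wedge\tau}\le x),\qquad 0\le x<R .
$$
For $t>0$, define $u$ on $I$ by $u(t,x)m(x)\,dx=P(Y_t\in dx,\ t<\tau)$, with $u=0$ for $x\le\Lambda_t$. The particles stopped by time $t$ lie in $[0,\Lambda_t]$ and have mass $M(\Lambda_t)$. Therefore
$$
Q(t,x)=\int_{\Lambda_t}^x(1-u)\,m\,dy\qquad\text{for }x\ge\Lambda_t . \tag{4}
$$
By Lemma 3,
$$
\text{if }\Lambda\text{ is admissible, then }Q(t,\cdot)\le0\text{ on }[0,\Lambda_t]. \tag{5}
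$$

**Lemma 4.**

1. $Q$ is locally bounded on $[0,T)\times[0,R)$. If $x$ is not an atom of $\mu$, then $Q(\cdot,x)$ is continuous on $[0,T)$.
2. On $(0,T)\times I$, we have $u\in L^\infty_{\rm loc}$ and $u_x\in L^2_{\rm loc}$.
3. For a.e. $x$, the function $Q(\cdot,x)$ is locally absolutely continuous on $(0,T)$, and $\partial_tQ=-\frac12mu_x$.

*Proof.* Part 1. Choose $h>0$ with $t+h<T$. A path that hits $0$ has been stopped, so the strong Markov property gives
$$
P\big(\min_{[0,t]}Y\le x\big)\;P_x(Y\text{ hits }0\text{ by time }h)\le M(\Lambda_{t+h}).
$$
The second factor is positive, so $\{\min_{[0,t]}Y\le x\}$ has finite measure. This gives local boundedness. It also justifies dominated convergence and Fubini's theorem below.

The function $r\mapsto\mathbf 1\{Y_{r\wedge\tau}\le x\}$ is continuous at $t$ unless $\tau\ge t$ and $Y_t=x$. That event is null if $t>0$, and also if $t=0$ and $\mu(\{x\})=0$. Continuity follows.

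Part 2. The measure $P(Y_t\in dx)\,dt$ is locally finite and solves the forward equation of $Y$ in distributions. By interior parabolic regularity it has a smooth density. This density dominates $p:=mu$, so $p\in L^\infty_{\rm loc}$.

For $0\le\chi\in C_c^\infty((0,T)\times I)$, Itô's formula gives
$$
\iint(\chi_t+L\chi)\,p=E[\chi(\tau,Y_\tau);\ \tau<T]\ge0 .
$$
Thus $p_t\le\frac12p_{xx}-(cp)_x$, where $c=m'/(2m)$. Convolve this inequality with a nonnegative space-time kernel of width $\varepsilon$, multiply by $\chi^2p^\varepsilon\ge0$, and integrate by parts. The functions $p^\varepsilon$ and $(cp)^\varepsilon$ are uniformly bounded on the support of $\chi$, so
$$
\tfrac12\iint\chi^2|p^\varepsilon_x|^2\le C+C\iint\chi\,|p^\varepsilon_x|
$$
with $C$ independent of small $\varepsilon$. Hence $\chi p_x^\varepsilon$ is bounded in $L^2$, and $u_x\in L^2_{\rm loc}$.

Part 3. For $\varphi\in C_c^\infty(0,R)$, let $\psi(y)=\int_y^R\varphi$. Then $E\psi(Y_{t\wedge\tau})=\int\varphi\,(M-Q(t,\cdot))\,dx$. Itô's formula gives, for $0<s<t<T$,
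$$
\int\varphi\,\big(Q(t,\cdot)-Q(s,\cdot)\big)\,dx=\tfrac12\int_s^t\!\!\int(m\varphi)'u=-\tfrac12\int_s^t\!\!\int\varphi\,mu_x .
$$
So, for a.e. $x$, the integrated form of the claim holds for all rational $s,t$. By part 1 it holds for all $s,t$. ∎

Write $q^\pm=\max(\pm q,0)$. Fix convex nonincreasing functions $\beta_n\in C^2(\mathbb R)$ that vanish on $[0,\infty)$ and converge uniformly to $q\mapsto q^-$.

**Lemma 5 (energy inequalities).** For a.e. $t$, and for every $z\in[\Lambda_t,R)$ with $Q(t,z)\ge0$,
$$
\int_0^z\partial_t\beta_n(Q)\,\frac{dx}m\le0. \tag{6}
$$
If $0\le\varphi\in W^{2,\infty}$ has compact support in $[0,R)$, and $0\le s<t<T$, then
$$
\frac12\int_s^t\varphi(\Lambda_r)\,dr\le\int\varphi\,Q^+(s,\cdot)\,\frac{dx}m+\frac12\int_s^t\!\!\int\Big|\Big(\frac{\varphi'}m\Big)'\Big|\,Q^+\,dx\,dr. \tag{7}
$$

*Proof.* For a.e. $t$, the function $u(t,\cdot)$ belongs to $H^1_{\rm loc}(I)$ and vanishes for $x\le\Lambda_t$. Fix such a $t$, and let $\gamma\in C^2$ be convex. By Lemma 4,
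$$
m^{-1}\partial_t\gamma(Q)=\tfrac12\gamma'(Q)(1-u)_x ,
$$
and this vanishes for $x<\Lambda_t$. Integrate by parts on $[\Lambda_t,z]$, using (4) and $u(t,\Lambda_t)=0$:
$$
\begin{aligned}
2\int_0^z\varphi\,\partial_t\gamma(Q)\frac{dx}m={}&\big[\varphi\,\gamma'(Q)(1-u)\big](t,z)-\gamma'(0)\varphi(\Lambda_t)\\
&-\int_{\Lambda_t}^z\frac{\varphi'}m\,\gamma(Q)_x\,dx-\int_{\Lambda_t}^z\varphi\,\gamma''(Q)(1-u)^2m\,dx .
\end{aligned}
$$
The last integral is nonnegative. Taking $\varphi\equiv1$ and $\gamma=\beta_n$ gives (6), because $\beta_n'=0$ on $[0,\infty)$.

For (7), take $\gamma(q)=q+\beta_n(q)$, and take $z$ beyond the support of $\varphi$. Then $\gamma(0)=0$ and $\gamma'(0)=1$. A second integration by parts gives
$$
2\int\varphi\,\partial_t\gamma(Q)\frac{dx}m\le-\varphi(\Lambda_t)+\int_{\Lambda_t}^R\Big(\frac{\varphi'}m\Big)'\gamma(Q)\,dx .
$$
Integrate in time and let $n\to\infty$, so that $\gamma(q)\to q^+$ uniformly. Then drop the nonnegative term at the final time. The case $s=0$ follows from Lemma 4(1). ∎

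The next proposition is the central estimate.

**Proposition 6.** Let $Y^1\ge Y^2$ be two copies of the diffusion on one measure space, possibly with different initial measures. Let $\Lambda^1\le\Lambda^2$ be solutions for them, with associated $\tau^i$ and $Q^i$. Suppose that $\Lambda^2$ is admissible. Then for every $t<T$,
$$
(Q^1-Q^2)(t,x)\ge P(\tau^2\le t<\tau^1,\ Y^1_t>x)\qquad\text{for }x\ge\Lambda^2_t, \tag{8}
$$
$$
\int_0^{\Lambda^2_t}(Q^1-Q^2)(t,x)\,\frac{dx}m\ \ge\ \int_0^{\Lambda^2_t}(Q^1)^+(t,x)\,\frac{dx}m . \tag{9}
$$

*Proof.* We have $\tau^2\le\tau^1$. Let $x\ge\Lambda^2_t$. If $\tau^2\le t$, then $Y^2_{t\wedge\tau^2}\le x$. If $\tau^2>t$, neither path has stopped, and $Y^2_t\le Y^1_t$. Hence
$$
\{Y^1_{t\wedge\tau^1}\le x\}\subset\{Y^2_{t\wedge\tau^2}\le x\}.
$$
The difference of these events contains the event in (8), which proves (8). In particular,
$$
Q^1(r,\Lambda^2_r)\ge Q^2(r,\Lambda^2_r)=0\qquad\text{for all }r<T. \tag{10}
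$$

For $x<\Lambda^2_t$, let $s(x)=\inf\{r:\Lambda^2_r>x\}\le t$. We claim that, for a.e. such $x$,
$$
Q^1(s(x),x)\ge Q^2(s(x),x)=Q^2(t,x). \tag{11}
$$
If $s(x)>0$, the inequality follows from (8) at times $r\uparrow s(x)$ and continuity in time. If $s(x)=0$, it follows from $Y^1_0\ge Y^2_0$. The equality holds because $\partial_tQ^2=0$ behind the front $\Lambda^2$, by Lemma 4(3).

Let $0<\varepsilon<t$. Fubini's theorem, (6) and (10) give
$$
\int_0^{\Lambda^2_t}\Big[\beta_n(Q^1(t,x))-\beta_n\big(Q^1(s(x)\vee\varepsilon,x)\big)\Big]\frac{dx}m=\int_\varepsilon^t\!\int_0^{\Lambda^2_r}\partial_r\beta_n(Q^1)\,\frac{dx}m\,dr\le0 .
$$
Let $\varepsilon\downarrow0$, then let $n\to\infty$, and use (11). We obtain
$$
\int_0^{\Lambda^2_t}(Q^1)^-(t,x)\,\frac{dx}m\le\int_0^{\Lambda^2_t}(Q^2)^-(t,x)\,\frac{dx}m .
$$
For $t=0$ this is immediate from (11). By (5), $(Q^2)^-=-Q^2$ on $[0,\Lambda^2_t]$. Substituting $Q^1=(Q^1)^+-(Q^1)^-$ gives (9). ∎

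## 4. Proof of Theorem A

By Lemma 1, the least solution $\Lambda^1$ exists and is admissible. If $\mu([0,R))<\sup M$, a constant barrier is a supersolution, so we may take $T=\infty$.

**Uniqueness.** Let $\Lambda^2$ be any admissible solution, and take $Y^1=Y^2=Y$. Then $\Lambda^1\le\Lambda^2$ and $u^1\ge u^2$.

Fix $t<T$ and $z\in(\Lambda^2_t,R)$. Let $\varphi$ be smooth and nonincreasing, equal to $1$ on $[0,z]$, and compactly supported in $[0,R)$. The functions $Q^1$ and $Q^2$ agree at time $0$, and $u^i(r,0)=0$. Lemma 4 therefore gives
$$
\int\varphi\,(Q^1-Q^2)(t,x)\,\frac{dx}m=\frac12\int_0^t\!\!\int\varphi'\,(u^1-u^2)\,dx\,dr\le0 .
$$
By (9), the interval $[0,\Lambda^2_t]$ contributes a nonnegative amount to the left side. So the right side of (8) vanishes for a.e. $x\in(\Lambda^2_t,z)$. Hence
$$
P(\tau^2\le t<\tau^1,\ Y_t>\Lambda^2_t)=0\qquad\text{for every }t<T. \tag{12}
$$

Suppose that $\Lambda^1_t<\Lambda^2_t$ for some $t$. Then $P(\tau^2\le t<\tau^1)>0$. So for some $\varepsilon>0$, the event
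$$
\{\tau^2\le t<\tau^1,\ Y_t>\Lambda^1_t+\varepsilon\}
$$
has positive measure. Choose $h>0$ with $t+h<T$ and $\Lambda^1_{t+h}<\Lambda^1_t+\varepsilon$. On this event, with positive conditional probability, $Y$ stays above $\Lambda^1_t+\varepsilon$ during $[t,t+h]$ and ends above $\Lambda^2_{t+h}$. This contradicts (12) at time $t+h$. Therefore $\Lambda^1=\Lambda^2$.

**The solution is physical.** Write $\Lambda=\Lambda^1$. By (2), the infimum in (1) is at least $\Lambda_t$. Suppose that it is larger. For $z\ge\Lambda_t$ we have $A^\Lambda(t,z)=\{Y_{t\wedge\tau}\le z\}$. Together with (5), this shows that $Q(t,\cdot)\le0$ on $[0,z_1)$ for some $z_1>\Lambda_t$.

Apply (7) on $[t,t+h]$, with $\varphi$ supported in $[0,z_1)$ and equal to $1$ near $[0,\Lambda_t]$. For small $h$, the left side equals $h/2$. The first term on the right vanishes, and the second is $o(h)$ by Lemma 4(1). This is a contradiction. ∎

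## 5. Proof of Theorem B

Let $q,\tilde q:(0,\alpha)\to[0,\infty)$ be the quantile functions of $\mu,\tilde\mu$, so that $\int_0^\alpha|q-\tilde q|\le\delta$. On the product of $(0,\alpha)$ with Wiener space, set
$$
Y^1=\max(q,\tilde q)+B,\qquad Y^2=\min(q,\tilde q)+B .
$$
Let $\Lambda^1,\Lambda^2$ be their least solutions. By Theorem A and Lemma 1, both $\Lambda$ and $\tilde\Lambda$ lie between $\Lambda^1$ and $\Lambda^2$. It suffices to bound $\Lambda^2_t-\Lambda^1_{t+h}$.

Optional stopping gives, for every $r\ge 0$,
$$
\int_0^\infty(Q^1-Q^2)(r,x)\,dx=E\big[Y^1_{r\wedge\tau^1}-Y^2_{r\wedge\tau^2}\big]=E[Y^1_0-Y^2_0]\le\delta .
$$
Proposition 6 then yields
$$
\int_0^{\Lambda^2_r}(Q^1)^+(r,x)\,dx+E\big[(Y^1_r-\Lambda^2_r)^+;\ \tau^2\le r<\tau^1\big]\le\delta. \tag{13}
$$

**Step 1.** We show that
$$
\Lambda^2_t\le\Lambda^1_{t+4\delta}+3\sqrt\delta\qquad\text{for all }t\ge0. \tag{14}
$$
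Put $x_0=\Lambda^2_t$ and $\ell=3\sqrt\delta$, and suppose that $\Lambda^1_{t+4\delta}<x_0-\ell$. Choose a piecewise quadratic $\varphi\in W^{2,\infty}$ with $0\le\varphi\le1$, equal to $1$ on $[0,x_0-\ell]$, equal to $0$ on $[x_0,\infty)$, and with $|\varphi''|\le4/\ell^2$.

Apply (7) to $\Lambda^1$ on $[t,t+4\delta]$. Since $x_0\le\Lambda^2_r$ for $r\ge t$, the bound (13) gives
$$
2\delta\le\delta+\frac12\cdot4\delta\cdot\frac4{9\delta}\cdot\delta=\frac{17}9\,\delta .
$$
This contradiction proves (14). For $4\delta\le h\le8\delta$, (14) implies (3).

**Step 2.** Let $h\ge8\delta$, and suppose that $D:=\Lambda^2_t-\Lambda^1_{t+h}>0$. Put $r=t+4\delta$. By (14),
$$
\Lambda^1_r\ge\Lambda^2_t-3\sqrt\delta,\qquad \Lambda^2_r\le\Lambda^1_{t+h}+3\sqrt\delta\le\Lambda^2_t+3\sqrt\delta .
$$
So the event $G=\{\tau^2\le r<\tau^1\}$ has measure $g=\Lambda^2_r-\Lambda^1_r\le6\sqrt\delta$. By (13),
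$$
E[Y^1_r-\Lambda^1_r;\ G]\le\delta+g^2\le37\delta .
$$
A Brownian motion started at $a>0$ stays positive for time $s$ with probability at most $a\sqrt{2/(\pi s)}$. Since $t+h-r\ge h/2$, the Markov property gives
$$
D\le P\big(G\cap\{\tau^1>t+h\}\big)\le37\delta\cdot\frac2{\sqrt{\pi h}}\le\frac{42\,\delta}{\sqrt h}.
$$
This proves (3). The bound on $d$ follows by taking $h=13\delta^{2/3}$ and using symmetry.

**Optimality.** Let $\mu$ and $\tilde\mu$ be point masses of weight $a$ at $0$ and at $2a$ respectively, where $2a^2=\delta$. Then $\Lambda\equiv a$ and $\tilde\Lambda\le a$. For $h\ge4\delta$,
$$
\Lambda_0-\tilde\Lambda_h\ge a\,\mathbb P\big(\min_{[0,h]}B>-a\big)=a\,\mathbb P(|B_h|<a)\ge\frac{\delta}{3\sqrt h}.\qquad∎
$$

## 6. Proof of Theorem C

For $\eta\in\mathbb R$, let $\Lambda^{(\eta)}$ be the least solution for the shifted paths $Y-\eta$. By Lemma 1 it is nondecreasing in $\eta$. The comparison of particles with deterministic barriers follows [DT, BFH].

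**Lemma 7.** Let $P$ be any measure of mass $\alpha$ on continuous paths with $Y_0\ge0$, and let $\eta>0$. With probability at least $1-4e^{-2N\eta^2/\alpha^2}$,
$$
\Lambda^{(-\eta)}-\eta\le\Lambda^N\le\Lambda^{(\eta)}+\eta\qquad\text{on }[0,\infty).
$$

*Proof.* We use the Dvoretzky–Kiefer–Wolfowitz inequality [Ma]: the empirical distribution function of $N$ i.i.d. variables satisfies $\mathbb P(\sup|F_N-F|\ge\varepsilon)\le2e^{-2N\varepsilon^2}$.

The barrier $b=\Lambda^{(\eta)}+\eta$ satisfies $P(\tau^b\le t)=b_t-\eta$. Apply the inequality to $\tau^b$. Outside an event of probability at most $2e^{-2N\eta^2/\alpha^2}$, the barrier $b$ is a supersolution for $P_N$, and so $\Lambda^N\le b$.

For the lower bound, work with the paths $X=Y+\eta$ and their least solution $a=\Lambda^{(-\eta)}$. When $\tau^a<\infty$, the point $(\tau^a,X_{\tau^a})$ lies in the graph of $a$. Put $V=\tau^a+X_{\tau^a}$, with $V=\infty$ if $\tau^a=\infty$. Then $A^a(t,z)=\{V\le t+z\}$ for $(t,z)$ in the graph.

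Apply the inequality to $V$ and use (2). Outside an event of probability at most $2e^{-2N\eta^2/\alpha^2}$,
$$
P_N(A^a(t,z))>z-\eta\qquad\text{on the whole graph of }a.
$$
For the paths $X$, the barrier $b'=\Lambda^N+\eta$ satisfies $P_N(\tau^{b'}\le t)=b'_t-\eta$. If $a_t\ge b'_t$ for some $t$, Lemma 2 gives a point of the graph with $P_N(A^a(s,z))\le z-\eta$, a contradiction. Hence $a<b'$. ∎

**Upper bound.** Take $\eta=\alpha\varepsilon$. A path that starts in $(-\infty,0]$ is stopped at once. So $\Lambda^{(\pm\eta)}$ are the physical solutions for the initial positions $(Y_0\mp\eta)^+$. Theorem B applies with $\delta=\alpha\eta$, and Lemma 7 gives the tail bound. Since $d(\Lambda^N,\Lambda)\le\alpha$, integrating the tail gives the bound on the mean.

**Lower bound.** Let $\mu$ be Lebesgue measure on $[0,1]$. The constant $1$ is an admissible solution, so $\Lambda\equiv1$. Put $\eta=N^{-1/2}$ and $h=N^{-1/3}$. Let $\tau_i$ be the absorption times of the particles, and set
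$$
S_t=\frac1N\sum_iY^i_{t\wedge\tau_i},\qquad U=\frac1N\sum_i(Y^i_\eta-1)^+,\qquad\lambda=\Lambda^N_\eta .
$$
By Lemma 3, the stopped particles contribute at most $\int_0^\lambda(\lambda-z)\,dz$ to $S_\eta$. Therefore
$$
S_\eta\le\tfrac12\lambda^2+(1-\lambda)+U=\tfrac12+\tfrac12(1-\lambda)^2+U .
$$
The process $S$ is a martingale, and $\mathbb E(S_\eta-S_0)^2\le\eta^3$. Also $\mathbb EU\le\eta/4$ and $\operatorname{Var}U\le\eta^3$. So, with probability tending to one, $S_\eta-S_0\ge-\eta/2$ and $U\le\eta/2$.

By the central limit theorem, $\mathbb P(S_0\ge\frac12+3\eta)\to p_0>0$. Hence, with probability at least $p_0-o(1)$,
$$
\Lambda^N_\eta\le1-2\sqrt\eta. \tag{15}
$$

Let $H$ be the set of paths that stay above $1-2\sqrt\eta$ on $[0,\eta]$ and above $1$ on $[\eta,h]$. A path $Y_0+B$ belongs to $H$ if the following three independent events occur:

* $Y_0\ge1-\sqrt\eta$;
* $B>-\sqrt\eta$ on $[0,\eta]$, and $B_\eta\ge2\sqrt\eta$;
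* $B-B_\eta>-\sqrt\eta$ on $[\eta,h]$.

Thus $P(H)\ge c\sqrt\eta\sqrt{\eta/h}=ch$ for a constant $c\in(0,1)$. Since $Nh\to\infty$, we have $P_N(H)\ge ch/2$ with probability tending to one.

On the event (15), every particle in $H$ is alive at time $h$, because $\Lambda^N\le1$. So $\Lambda^N_h\le1-ch/2$ with probability at least $p_0-o(1)$. Since $\Lambda_0=1$, this forces $d(\Lambda^N,\Lambda)\ge ch/2$. ∎

## 7. Proof of Theorem D

Let $\Lambda^{(\eta)}(w)$ be the least solution for the paths $Y-\eta$ under $P^w$. Put
$$
\overline\Lambda_s(w)=\inf_{\eta>0}\Lambda^{(\eta)}_s(w),\qquad\underline\Lambda_s(w)=\sup_{\eta>0}\Lambda^{(-\eta)}_s(w).
$$
Then $0\le\underline\Lambda\le\Lambda^{(0)}\le\overline\Lambda\le\alpha$. By Lemma 1, if $|w-w'|\le\varepsilon$ on $[0,s']$ for some $s'>s$, then $\Lambda^{(\eta)}_s(w')\le\Lambda^{(\eta+\varepsilon)}_s(w)$. So $\overline\Lambda_s$ is upper semicontinuous in $w$, and $\underline\Lambda_s$ is lower semicontinuous. In particular, both are Borel functions of $w|_{[0,s']}$ for every $s'>s$.

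The next lemma says that a push of order $\sqrt t$, applied during $[0,t]$, lets the lower solution catch up with the upper one for all later times.

**Lemma 8.** Let $t,K>0$ and $f_s=K(s\wedge t)/\sqrt t$. If $\kappa:=\operatorname{osc}_{[0,t]}w+\sigma\sqrt t<K\sqrt t$, then
$$
\overline\Lambda_s(w)\le\underline\Lambda_s(w-f)+K\sqrt t\qquad\text{for all }s\ge t .
$$

*Proof.* Choose $\eta>0$ with $k:=K\sqrt t-2\eta>\kappa$. Put $X=Y-\eta$, $\Lambda=\Lambda^{(\eta)}(w)$ and $\Lambda'=\Lambda^{(-\eta)}(w-f)$. Under $P=P^w$, the two absorption times are
$$
\tau=\inf\{s:X_s\le\Lambda_s\},\qquad\tau'=\inf\{s:X_s\le\Lambda'_s+f_s-2\eta\}.
$$
For $s\ge t$, the second barrier equals $\Lambda'_s+k$. It suffices to show that $\Lambda_s<\Lambda'_s+k$ for all $s\ge t$.

On $\{\tau\le t\}$, conditionally on the path up to $\tau$, the increment $X_t-X_\tau$ is stochastically dominated by $\zeta=\operatorname{osc}_{[0,t]}w+\sigma\sqrt t\,|\xi|$, where $\xi$ is standard normal. Since $\mathbb E\zeta\le\kappa$, Lemma 3 gives, for every $z$,
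$$
P(\tau\le t,\ X_t\le z)\ge\mathbb E\big[(z-\zeta)\wedge\Lambda_t\big]\ge (z\wedge\Lambda_t)-\kappa. \tag{16}
$$

Take $y=\Lambda'_t+k$. Since $\{X_t\le y\}\subset\{\tau'\le t\}$, (16) gives $\Lambda'_t\ge (y\wedge\Lambda_t)-\kappa$. As $k>\kappa$, this forces $\Lambda_t<y$. Using (16) again,
$$
P(\tau\le t<\tau')\le\Lambda_t-P(\tau\le t,\ X_t\le y)\le\kappa. \tag{17}
$$

Suppose that there is a first time $s>t$ with $\Lambda_s\ge z:=\Lambda'_s+k$. Then $(s,z)$ lies in the graph of $\Lambda$. Since $\Lambda<\Lambda'+k$ on $[t,s)$,
$$
\{\tau<s\}\cup\{X_s\le z\}\subset\{\tau'\le s\}\cup\{\tau\le t<\tau'\}.
$$
By (2) and (17), $z\le\Lambda'_s+\kappa<z$, a contradiction. ∎

**The two envelopes agree.** Fix $s>0$, $K>0$ and $t\in(0,s)$. By Brownian scaling, the hypothesis of Lemma 8 fails for $w=\rho W$ with probability
$$
p(K)=\mathbb P\big(\rho\operatorname{osc}_{[0,1]}W+\sigma\ge K\big),
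$$
which does not depend on $t$. Let $\Psi=\underline\Lambda_s(\rho W)$. Lemma 8 and the Cameron–Martin formula give
$$
\mathbb E\,\overline\Lambda_s(\rho W)\le\mathbb E[\Psi Z_t]+K\sqrt t+\alpha\,p(K),\qquad Z_t=\exp\Big(-\frac{KW_t}{\rho\sqrt t}-\frac{K^2}{2\rho^2}\Big).
$$
The variable $Z_t$ is $\mathcal F^W_t$-measurable and has mean one. Its second moment $e^{K^2/\rho^2}$ does not depend on $t$. Hence
$$
\big|\mathbb E[\Psi Z_t]-\mathbb E\Psi\big|\le e^{K^2/(2\rho^2)}\,\big\|\mathbb E[\Psi\mid\mathcal F^W_t]-\mathbb E\Psi\big\|_{L^2}.
$$
The right side tends to $0$ as $t\downarrow0$, by backward martingale convergence and Blumenthal's zero–one law.

Let $t\downarrow0$ and then $K\to\infty$. We obtain $\mathbb E\,\overline\Lambda_s\le\mathbb E\,\underline\Lambda_s$. So, for almost every $w$,
$$
\underline\Lambda_s(w)=\Lambda^{(0)}_s(w)=\overline\Lambda_s(w)\qquad\text{for all rational }s>0. \tag{18}
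$$

**Conclusion.** Fix such a $w$. The solution $\Lambda^{(0)}(w)$ is admissible by Lemma 1. Let $\Lambda$ be any admissible solution, and let $\eta>0$. The barrier $b=\Lambda^{(\eta)}+\eta$ satisfies $P^w(\tau^b\le t)<b_t$ for all $t$. So Lemma 2 and (2) imply $\Lambda<b$.

Thus $\Lambda^{(0)}\le\Lambda\le\overline\Lambda$. By (18) and right-continuity, $\Lambda=\Lambda^{(0)}$. Adaptedness follows from (18), right-continuity and the measurability noted at the start of this section.

Finally, condition on $\rho W=w$, and apply Lemma 7 and the Borel–Cantelli lemma for each rational $\eta>0$. By (18), almost surely $\Lambda^N_s\to\Lambda^{(0)}_s$ for all rational $s>0$. Monotonicity extends the convergence to every continuity point $t>0$. ∎
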